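# Near-Optimal Online Dynamic $c$-Edge Connectivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $c$ and $\varepsilon>0$, we give a Las Vegas data structure that answers $c$-edge connectivity queries in a fully dynamic undirected graph in $O(\log^{1+\varepsilon} n)$ amortized expected time per operation. This is within a factor $\log^{\varepsilon} n$ of the lower bound of Pătraşcu and Demaine. The best previous online bounds were $O(\log^2 n(\log\log n)^2)$ for $c=2$ and $n^{o(1)}$ for $c\ge 3$, and logarithmic time was known only offline. We maintain a short sequence of contracted graphs that preserve small cuts. Each is far smaller than the one before, and is maintained using ordinary dynamic connectivity and a recursive structure for graphs with small components.

## 1 Introduction

A fully dynamic connectivity structure stores an undirected graph while edges are inserted and deleted, and reports how well two given vertices are connected. Write $\lambda(u,v)$ for the maximum number of edge-disjoint paths between $u$ and $v$. The two vertices are *$c$-edge connected* if $\lambda(u,v)\ge c$. The case $c=1$ is nearly settled. Huang et al. [10] achieve $O(\log n(\log\log n)^2)$ amortized expected time per operation, and Pătraşcu and Demaine [16] prove that $\Omega(\log n)$ is necessary.

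For larger $c$, logarithmic bounds have been known only *offline*, when all operations are given in advance. Peng, Sandlund and Sleator [17] obtain $O(\log n)$ time per operation for $2$- and $3$-edge and vertex connectivity. They halve the sequence recursively, each time replacing the unchanged part of the graph by a small equivalent graph. Chalermsook et al. [3] construct equivalents for every constant $c$, which gives polylogarithmic offline time for $c$-edge connectivity.

The *online* bounds are weaker. For $c=2$ the fastest structure, by Holm, Rotenberg and Thorup [9], takes $O(\log^2 n(\log\log n)^2)$ amortized time. Meierhans, Probst Gutenberg and Yeh [14] recently obtained a polylogarithmic worst-case bound for this case. For $c=3$ the long-standing $O(n^{2/3})$ bound [6] was improved by Jin and Sun [11], who achieve $n^{o(1)}$ for every constant $c$. The bounds for the global minimum cut are also $n^{o(1)}$ when the cut is small [5, 12].

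Peng et al. pointed out that a superlogarithmic lower bound for their problems would have to exploit the online model. We show that, for edge connectivity, there is almost nothing to exploit.

**Theorem 1.** *Fix an integer $c$ and a real $\varepsilon>0$. There is a Las Vegas data structure for an initially empty graph on $n$ vertices that supports the following operations:*

- *insert an edge;*
- *delete an edge;*
- *given $u$ and $v$, return $\min\{c,\lambda(u,v)\}$, together with a minimum $u$–$v$ cut if $\lambda(u,v)<c$.*

*Any $t$ operations take $O(n+t\log^{1+\varepsilon}n)$ expected time, even if each is chosen with knowledge of the earlier outputs.*

**Corollary 1.** *The smaller of $c$ and the size of the global minimum cut can be maintained under $t$ updates in $O((n+t)\log^{1+\varepsilon}n)$ expected time.*

As in [17], we keep a sequence of smaller and smaller equivalent graphs. Online, each of them costs at least one dynamic connectivity operation per update, so we cannot afford $\log n$ of them. Two constructions shorten the sequence.

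A *reducer* shrinks a graph by a factor as large as $2^{\log^{1-\varepsilon}n}$, using only a constant number of connectivity structures and one recursive structure whose components are small. It may turn one change of its input into several changes of its output, and this would compound along the sequence. A *filter* placed after each reducer removes the compounding.

Several ingredients come from earlier work. Contracting well-linked clusters, and bounding their number by repeated splitting, is the method of Chalermsook et al. [3]; hierarchies of such contractions appear in [11, 13]. Isolating small cuts by colorings is related to randomized contractions [4]. Replacing a part with small boundary by a smaller equivalent follows protrusion replacement, which Bertram et al. [2] made dynamic. Our one probabilistic argument is an encoding argument in the spirit of [15].

Our bounds are amortized and randomized, the constants grow rapidly with $c$ and $1/\varepsilon$, and we do not treat vertex connectivity. We assume that $c\ge2$ and that $n$ exceeds a constant depending on $c$ and $\varepsilon$. Parallel edges are allowed, with $n^{O(1)}$ edges in total. By restarting periodically we may also assume $t\le n^{O(1)}$.

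Section 2 sets up the framework and derives Theorem 1 from the reducer and the filter. Section 3 develops the splitting procedure that both use. Sections 4 and 5 construct them.

## 2 Online Framework

### 2.1 Linked Sets

Our multigraphs may have *terminals*, each of which sits at a vertex. Let $U$ be a set of edges of such a graph $G$. The *clusters* of $U$ are the components of $G-U$. The *ports* of $U$ are the terminals together with the two ends of each edge of $U$. We write $p_U(S)$ for the number of ports at vertices of $S$. The graph $G/U$ is obtained by contracting each cluster. It keeps the terminals, and its edge set is $U$.

**Definition 1.** The set $U$ is *linked* in $G$ if, for every cluster $X$ and every $S\subseteq X$, at least $\min\{c,\,p_U(S),\,p_U(X\setminus S)\}$ edges of $G-U$ join $S$ to $X\setminus S$.

**Lemma 1.** *Let $U$ be linked in $G$.*

*(a) If $B\subseteq U$ is linked in $G/U$, then $B$ is linked in $G$.*

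*(b) If $u$ and $v$ each carry $c$ terminals and $\lambda(u,v)<c$, then some minimum $u$–$v$ cut splits no cluster of $U$.*

*Proof.* Suppose a cut with fewer than $c$ edges splits a cluster $Y$ of $U$, and $r$ of its edges are edges of $G-U$ inside $Y$. Then one of the two parts of $Y$, say $Y_1$, has at most $r$ ports of $U$. Moving $Y_1$ across the cut removes those $r$ edges and adds at most one edge per port of $Y_1$.

For (b), $Y_1$ contains neither $u$ nor $v$, since $r<c$. So the move gives a $u$–$v$ cut that is no larger and splits fewer clusters.

For (a), let $S$ be a set inside a cluster $X$ of $B$ that violates Definition 1, and consider its cut in $G-B$. By symmetry, $Y_1\subseteq S$. If $k$ ports of $Y_1$ are ports of $B$, the move lowers the cut size by at least $k$, lowers $p_B(S)$ by $k$, and does not lower $p_B(X\setminus S)$. So $S$ still violates the definition. Repeating the move gives a violation in $G/U$. ∎

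### 2.2 Tools

A *network* is a loopless multigraph in which every vertex carries between $1$ and $\Delta=2c+1$ edges and terminals in total. Its components will have at most $2^a$ vertices, where always $\log^{\varepsilon/3}n\le a=O(\log n)$. Let $\tau(a)=a\log^2a$.

**Fact 1** (Huang et al. [10]). *There is a Las Vegas structure that maintains a spanning forest of an initially empty $n$-vertex graph under edge insertions and deletions in $O(\log n(\log\log n)^2)$ amortized expected time. The bound holds even if the adversary sees the internal state. Each update removes at most one forest edge and adds at most one.*

We use this bound with $n$ replaced by any upper bound $s$ on the size of a component. That form is not stated in [10], but their proof gives it. Their structure consists of one hierarchy tree per component, and an update touches only the trees of its endpoints. The parameter $n$ enters through their depth invariant, which says that the edges of depth at least $i$ form components with at most $n/2^{i-1}$ vertices. This invariant bounds all depths, weights and counters. With $s$ in place of $n$, it holds for $i=1$ by assumption, and the analysis is unchanged.

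This is the only place where we rely on the proof of a cited result. Using only the statement of Fact 1, the base case of our recursion still gives $O(\log^2n(\log\log n)^2)$ time for every fixed $c$.

After subdividing parallel edges, every connectivity update below therefore costs $O(\tau(a))$. As Fact 1 allows an adaptive adversary, we may charge exactly this amount per call and take expectations at the end. We store each spanning forest in Euler tour trees [8] and top trees [1]. In $O(a)$ time, these give sums and minima over a component, find a marked vertex in a component, and select the $k$-th vertex of a tree path.

The *chain graph* of an edge set $K$ represents $G/K$ with bounded degree. Its vertices are the ports of $K$. The ports of each cluster are arranged in a path, called a *chain*, and the two ends of each edge of $K$ are joined by that edge.

**Lemma 2.** *The chain graph can be maintained so that adding or removing a terminal, or moving an edge into or out of $K$, changes it in $O(1)$ places and takes $O(\tau(a))$ time.*

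*Proof.* Apply Fact 1 to $G-K$. List the ports at each vertex at one fixed occurrence of that vertex in the Euler tour, and let the chains follow the tours. An update splits and concatenates tours $O(1)$ times. The ports nearest to each affected position are found from port counts. ∎

### 2.3 Contractors

**Definition 2.** An *$a$-contractor* stores an initially empty network whose components have at most $2^a$ vertices. It maintains a linked set $U$ under these operations:

- *Add* creates a terminal at an old or new vertex, and *Remove* deletes a terminal.
- *Expose*$(e)$ ensures that $e\in U$.
- *Open*$(e)$, for $e\in U$, replaces $e$ by a terminal at each end.
- *Join* replaces two terminals at distinct vertices by an edge, which is placed in $U$.
- *Shrink*$(Z)$ takes all edges of the component $Z$ out of $U$.

During Add, Remove, Expose and Shrink, the contractor may add edges of the affected component to $U$. Each such addition is an *exposure*. The set $U$ changes in no other way.

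Open and Join leave the ports and clusters unchanged. Thus ports are created only by Add and by exposures. Two Adds and a Join insert an edge. An Expose, an Open and two Removes delete one.

Let $N$ be the number of operations so far, and $P$ the number of Adds, Removes and Exposes among them. Let $t(Z)$ be the number of terminals in $Z$. With sums taken over all Shrinks so far, put
$$L=P+\sum t(Z)+\zeta,\qquad V=\sum |Z|,$$
where $|Z|$ counts vertices. We call $L$ the *load*. The random variable $\zeta\ge0$ is common to all our structures and is defined in Section 3.3. It satisfies $\mathbb E\,\zeta=O(\log^3 n)$, and all bounds below hold deterministically in terms of it.

A contractor has *ratio* $\beta$ and *cost* $T$ if, at every moment, it has made $O(L+V/\beta)$ exposures and has spent $O(T\cdot(L+N+V/\beta))$ time. Hidden constants do not depend on $n$, $a$ or $\beta$. Our goal is ratio $\infty$, for which the term $V/\beta$ vanishes. Always keeping $U=E$ gives the *trivial* contractor, of ratio $2$ and cost $1$.

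**Lemma 3 (Reducer).** *Let $2\le\beta\le2^a$ and $2^{a'}\ge\beta^2a^4$. If there is an $a'$-contractor of ratio $\infty$ and cost $T'$, then there is an $a$-contractor of ratio $\beta$ and cost $\tau(a)+T'$.*

A *filter* is given a network $G$ and an edge set $K$, and maintains a set $B\subseteq K$ that is linked in $G/K$. It supports the operations of a contractor, with $B$ in the role of $U$. In addition, the user controls $K$:

- The user may add an edge to $K$ at any time, which may cause exposures in its component. An edge must be in $K$ before Expose is called on it. A joined edge enters both $K$ and $B$.
- With each Shrink$(Z)$, the user replaces the part of $K$ inside $Z$ by an arbitrary set.

Let $W$ count the ports of $K$ created so far. At a Shrink$(Z)$, all ports of the new $K$ in $Z$ count as created.

**Lemma 4 (Filter).** *For every constant $\varphi>0$ there is a filter that makes at most $O(L)+\varphi W$ exposures and spends $O(\tau(a)(L+N+W))$ time.*

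We prove these two lemmas in Sections 4 and 5. First we show how to combine them.

**Lemma 5.** *Let $a^+=a+\lceil\log\Delta\rceil$ and $2\le\beta\le2^a$. If there is an $a^+$-contractor of ratio $\beta$ and cost $T\ge\tau(a)$, then there is an $a$-contractor of ratio $\infty$ and cost $Ta/\log\beta$.*

*Proof.* Let $h=\lceil a^+/\log\beta\rceil$. We maintain sets
$$E=U_0\supseteq K_1\supseteq U_1\supseteq\dots\supseteq K_h\supseteq U_h,$$
and output $U_h$.

*Stage $i$.* Take the chain graph of $U_{i-1}$, replace each chain edge by $c$ parallel edges, and put a terminal on each port that is a terminal. This is a network $H_i$ with components of at most $2^{a^+}$ vertices. Store it in a copy $R_i$ of the given contractor, and let $K_i$ consist of the edges of $G$ in the output of $R_i$. A filter on $(G,K_i)$ produces $U_i$.

*Correctness.* Contract $H_i$ by the output of $R_i$. Every chain edge that is not a loop in the result is accompanied by all its parallel copies. Hence $K_i$ is linked in this contracted graph, and by Lemma 1(a) it is linked in $H_i$. Considering only cuts that split no chain, $K_i$ is linked in $G/U_{i-1}$. By Lemma 1(a) and induction, $K_i$ and $U_i$ are linked in $G$.

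*Operations.* Open and Join are passed to every $R_i$ and every filter. Add, Remove and Expose are handled for $i=1,\dots,h$ in turn. We bring $H_i$ up to date, deleting edges before inserting them, and pass any Expose on to $R_i$. Then we give the new edges of $K_i$ and the operation itself to the filter. Only chain edges are deleted from $H_i$ here, so $K_i$ only grows.

For Shrink$(Z)$, let $u_i$ be the number of ports of $U_i$ in $Z$. These counts are kept on a spanning forest of $G$, in time $O(h\,\tau(a))$ per Open or Join and $O(a)$ per change of a port. If $U_h$ has no edge in $Z$, we do nothing. Otherwise some $i_0$ satisfies $u_{i_0-1}\le\beta u_{i_0}$, because $u_h\ge1$ and $u_0\le\Delta2^a\le\beta^h$. For $i=i_0,\dots,h$, we bring $H_i$ up to date, shrink the component of $H_i$ that represents $Z$ (if there is one), and shrink $Z$ in the filter with the new $K_i$.

*Analysis.* Let $X_i$ count the exposures into $U_i$, with $X_0=0$. At most $P+2X_i$ ports of $U_i$ are ever created, and no more are destroyed. By Lemma 2, the load of $R_i$ is $O(L+X_{i-1})$.

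Next consider the size of a component shrunk by $R_i$.

- If $i>i_0$, it is at most $t(Z)$ plus twice the number of exposures into $U_{i-1}$ during this call.
- If $i=i_0$, it is at most $\beta u_i$. Here $u_i-t(Z)$ ports of $U_i$ are destroyed by this call.

So the quantity $V/\beta$ of $R_i$ is $O(L+X_{i-1}+X_i)$, and so is the number of its exposures. Every port counted by the filter's $W$ is due to an Add or an exposure in $R_i$, or is a terminal of a shrunk component. Hence $W\le C(L+X_{i-1}+X_i)$ for a constant $C$ that does not depend on $\varphi$.

Take $\varphi=1/(4C)$. Lemma 4 gives
$$X_i\le C'L+\tfrac14X_{i-1}+\tfrac14X_i$$
for a constant $C'$. By induction, $X_i\le2C'L$ for all $i$. Each stage therefore takes $O(T(L+N))$ time. ∎

*Proof of Theorem 1.* Let $\eta=\lceil\log^{\varepsilon/3}n\rceil$. We claim that there is an $a$-contractor of ratio $\infty$ and cost $\eta^2\tau(a)$.

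If $a\le\eta^2$, apply Lemma 5 to the trivial contractor. Otherwise let $\beta=2^{\lceil a/\eta\rceil}$ and $a'=\lceil3a/\eta\rceil$. Then $2^{a'}\ge\beta^2(a^+)^4$, since $a/\eta>\eta$ and $\log a=O(\log\log n)$. By induction there is an $a'$-contractor of cost $\eta^2\tau(a')=O(\eta\,\tau(a))$. Lemmas 3 and 5 give an $a$-contractor of cost $O(\eta\cdot\eta\,\tau(a))$. The induction has $O(1/\varepsilon)$ levels, so the hidden constants stay bounded.

Now replace each vertex of the input graph by a path of copies, with $c$ parallel edges between consecutive copies. The first copy is its *head*, and there is one further copy for each incident edge. This gives a network with $a=O(\log n)$ and the same cuts of size less than $c$. An update becomes $O(1)$ contractor operations.

For a query, add $c$ terminals at each of the two heads. If the heads lie in different components, the answer is $0$. Otherwise shrink their component $Z$. If they then lie in one cluster, the answer is $c$ by Lemma 1(b). If not, run at most $c$ augmenting path searches in the part of $G/U$ that represents $Z$, using the chain graph of $U$. By Lemma 1(b), this gives the answer and the cut. Finally remove the terminals.

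The searches take time linear in the number of exposures made by this Shrink. The total load is $O(t+\zeta)$, and the cost is $\eta^2\tau(a)=O(\log^{1+\varepsilon}n)$. Taking expectations proves the theorem. ∎

*Proof of Corollary 1.* We postpone updates, as in [7]. For each $k\le c$, keep a $k$-edge connected graph consisting of the current edges and some *pending* edges. Initially $k$ copies of a spanning path are pending, and every deleted edge becomes pending.

After each update, remove pending edges one at a time. If the ends of the removed edge are no longer $k$-edge connected, put it back and stop. The current graph is $k$-edge connected exactly when no pending edge remains. This uses $O(n+t)$ operations of Theorem 1. ∎

## 3 Splitting with Colors and Labels

The reducer and the filter each have sets $B\subseteq K$ and must keep $B$ linked in $G/K$. This section describes the machinery that they share.

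Clusters of $K$ are called *nodes*. Edges of $K\setminus B$ are *live*, and ports of $B$ are *dead*. To *cut* a live edge is to move it into $B$. Let $\Gamma$ be the chain graph of $K$ with the edges of $B$ left out. Its components are *pieces*, so a piece consists of the ports of $K$ in one cluster of $B$. The *volume* of a part of $\Gamma$ is its number of ports, and $d(\cdot)$ is its number of dead ports.

Each node has a *type*, stored with its Euler tour. The type is constant on each cluster of $B$, and is inherited when nodes split or merge. A *step* is one of the following:

- adding or removing a terminal;
- an edge entering $K$ as a live edge, or a live edge leaving $K$;
- cutting an edge, or making an edge of $B$ live, which happens only in a Shrink;
- changing the type at one port;
- visiting one terminal of a component being shrunk.

Open and Join do not affect $\Gamma$. We write $M$ for the number of steps so far.

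### 3.1 Blocks

Let $\ell$ be a constant to be chosen later, and $R=(c+1)\ell$. We *color* the live edges so that two edges with ports at distance at most $R$ in $\Gamma$ have different colors. Since $\Gamma$ has maximum degree $3$, a constant palette suffices, and $O(1)$ greedy recolorings restore the property after a step.

Each live edge also has a *label*, uniform in $\{1,\dots,c\}$. It is drawn afresh whenever the edge becomes live or changes type.

Let $A$ be a set of $c-1$ colors, and call a live edge with a color in $A$ an *$A$-edge*. Let $\Gamma_A$ be $\Gamma$ without the $A$-edges. For a label $j$, let $\Gamma_{A,j}$ be $\Gamma_A$ together with the $A$-edges labeled $j$.

The components of $\Gamma_A$ are *blocks*. Each is a union of nodes. A block is *tiny* if its volume is at most $\ell$. For fixed $A$, a *pocket* is a component of the subgraph of $\Gamma$ induced by the tiny blocks.

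**Lemma 6.** *(a) A block of volume $x>\ell$ is incident to at most $cx/\ell$ $A$-edges.*

*(b) A pocket is incident to fewer than $c$ $A$-edges and has volume at most $c\ell$.*

*Proof.* For (a), fix a color, and choose in the block one port of each incident edge of that color. The balls of radius $\ell$ around these ports, taken within the block, are disjoint. Each has more than $\ell$ ports. So there are at most $x/\ell$ such edges.

For (b), suppose the pocket has $c$ incident $A$-edges. Grow a connected union of its blocks one block at a time. Each added block is reached through a new $A$-edge, so some union of at most $c+1$ blocks is incident to $c$ $A$-edges. Two of them share a color and are at distance less than $R$, a contradiction. With fewer than $c$ $A$-edges, the pocket has at most $c$ blocks. ∎

Some types are *active*, and each active type has a threshold $Q>c\ell$. In a piece of that type, a block is *large* if its volume is at least $Q$, and *medium* if it is neither tiny nor large.

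We also fix $q\ge c^2\ell$ with $q=(\log a)^{O(1)}$. Every inactive piece will have volume at most $q$ or contain no live edge.

A *violator* in a piece $X$ is a connected set $S$ of nodes, of volume at most $q$, such that fewer than $\min\{c,d(S),d(X\setminus S)\}$ live edges leave $S$. A component of $\Gamma_{A,j}$ is *big* if its volume exceeds $c\ell$. We maintain three conditions.

- **(C1)** No active piece has a medium block, for any $A$.
- **(C2)** Each active piece has at most one big component of $\Gamma_{A,j}$, for every $A$ and $j$.
- **(C3)** There is no violator.

**Lemma 7.** *If (C1)–(C3) hold, then $B$ is linked in $G/K$.*

*Proof.* Otherwise the nodes of some piece $X$ can be divided into two sides joined by a set $F$ of live edges, where $|F|<c$ and each side has more than $|F|$ dead ports. As $X$ is connected, $F$ is nonempty.

We claim that one side has volume at most $q$. This is clear if $X$ is inactive. If $X$ is active, choose $A$ containing the colors of $F$, and a label $j$ that does not occur in $F$. Each component of $\Gamma_{A,j}$ in $X$ lies on one side. By (C2), one side has no big component, and hence no large block. By (C1), it consists of tiny blocks. It has fewer than $c$ connected parts, each inside a pocket, so its volume is at most $c^2\ell$.

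This side has more dead ports than leaving edges, so the same holds for one of its connected parts. That part is a violator, contrary to (C3). ∎

### 3.2 The Repair Loop

There is one repair for each condition. A medium block is passed to a *handler*, which differs between the reducer and the filter and always makes at least one step. A violator is repaired by cutting the live edges that leave it.

Suppose an active piece $X$ satisfies (C1) but has two big components of $\Gamma_{A,j}$. By Lemma 6(b), each contains a large block. Let $\mathcal Y$ be the family of large blocks in one of them, and $\mathcal Y'$ the family of all other large blocks of $X$. A *link* is either

- a live edge between a block of $\mathcal Y$ and a block of $\mathcal Y'$, or
- the set of all $A$-edges incident to a pocket that is adjacent to both families.

Distinct links are disjoint, and each has fewer than $c$ edges. No link has all its edges labeled $j$, since it would then connect the two families in $\Gamma_{A,j}$. To *separate* $X$, we cut the edges of all links. There is at least one link, and afterwards no piece meets both families.

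To locate failures we keep a queue of ports. After a step, we append every port that is new or whose type changed. We also append every port whose incident edges in $\Gamma$ changed, including their colors and labels. Before a step that adds a dead port to a piece, we append $c$ dead ports of that piece, or all of them if there are fewer. A Shrink appends all terminals of its component.

At the end of each operation we run the following loop until the queue is empty. Take the first port $x$, skipping it if it no longer exists, and let $X$ be its piece.

1. If $X$ fails (C1), call the handler on a medium block of $X$.
2. Otherwise, if $X$ fails (C2), separate $X$.
3. Otherwise, if $x$ lies in a violator, repair that violator.

If a repair was made, append $x$ again. Ports and edges carry their creation times as identifiers. All ties are broken by identifiers, and the edges of a repair are cut in that order.

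**Lemma 8.** *When the queue is empty, (C1)–(C3) hold. The loop makes $O(M)$ iterations. The steps and the loop take $O(\tau(a)M)$ time, apart from the handler and the search for links.*

*Proof.* We show that every piece failing (C1) or (C2), and every violator, contains a queued port. Discarding $x$ preserves this. A piece in which a step queues no port is unchanged by that step.

Now let $S$ be a violator after a step that queues none of its ports. Before the step, $S$ was the same connected set of nodes, with the same volume, leaving edges and dead ports. If it was not then a violator, $d(X\setminus S)$ was less than $c$ and has grown. Outside a Shrink, this means that a dead port was added to $X$, so one of the dead ports queued beforehand lies in $S$. After a Shrink, every violator in the component contains a terminal, and that terminal is queued.

Each step appends $O(1)$ ports, and each repair makes a step. So there are $O(M)$ iterations.

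We apply Fact 1 to the constantly many graphs $\Gamma$, $\Gamma_A$ and $\Gamma_{A,j}$. For each threshold, mark the smallest port of every medium block. Also mark the smallest port of every big component. A step changes $O(1)$ marks. On the spanning forest of $\Gamma$, keep the two smallest marks of each kind, the number of dead ports, and the $c$ smallest dead ports. Conditions (C1) and (C2) can then be tested for a piece in $O(a)$ time.

To find a violator containing $x$, start with $F=\emptyset$. Explore $\Gamma-F$ from $x$ until $q+1$ ports are reached or the component is exhausted, and in the latter case test that component. If $|F|<c-1$, branch on adding to $F$ each live edge seen. As long as $F$ is a proper subset of the edges leaving a violator that contains $x$, another of those edges is seen. So every such violator is found, in time $q^{O(c)}=O(a)$. ∎

### 3.3 Counting Cut Edges

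Let $\sigma=2\cdot3^{2c-1}$. Let $\mu$ count the appearances of dead ports other than those caused by repairing violators. At a Shrink, all terminals of the component appear anew. Pieces whose type excludes violators may be left out of this count.

**Lemma 9.** *At most $c\sigma\mu$ edges are cut in repairing violators.*

*Proof.* Put $f(0)=0$ and $f(p)=3^p$ for $1\le p\le2c$, and continue $f$ linearly with slope $\sigma$. This function is convex and superadditive, and its increments are at most $\sigma$. Let $\Phi=\sum_X f(d(X))$, summed over the pieces being counted. Each appearance counted by $\mu$ raises $\Phi$ by at most $\sigma$. Apart from these, and from the repairs considered next, $\Phi$ does not increase.

Suppose a violator with $s<c$ leaving edges is repaired in a piece with $p$ dead ports. Then $p\ge2s+2$. Afterwards the two sides have $p+2s$ dead ports in total, and each has at least $2s+1$. By convexity they contribute at most $f(2s+1)+f(p-1)$. Also
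$$f(p)-f(p-1)\ge f(2s+2)-f(2s+1)>f(2s+1).$$
So each such repair lowers $\Phi$ by at least one. ∎

To bound the links, fix an active type with threshold $Q$, and let $\Lambda\ge\log Q$. Suppose that the clusters of $B$ of this type have *weights* of at most $2^\Lambda$. We require weights to be additive over nodes, with each node weighing at least its volume divided by $\Delta$. Let $\omega$ be the total weight ever added to clusters of this type. A cluster that acquires the type, or is formed by a Shrink, counts with its whole weight.

**Lemma 10.** *There is a random variable $z\ge0$ with $\Pr[z>y]\le e^{-y}$ such that, at all times, the separations of this type have cut*
$$O(\Lambda^2\omega/Q+M/Q+z)$$
*edges. Finding these edges takes $O(\tau(a)+a\Lambda)$ time each.*

*Proof. Finding the links.* Let $C$ be the big component that contains $\mathcal Y$. Call a live edge *crossing* if one end is in a block of $\mathcal Y'$ and the other is in a block of $\mathcal Y$ or in a pocket adjacent to such a block. Every link contains a crossing edge, and every crossing edge lies in a link.

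We delete crossing edges tentatively from $\Gamma$ and $\Gamma_{A,j}$. This leaves $C$, the blocks and the pockets intact. While the piece of $C$ has another big component, explore $c\ell+1$ ports of each of the two components. This finds one port in $\mathcal Y$ and one in $\mathcal Y'$.

Now binary search on the tree path between these ports. A probe that lands in a pocket is moved along the path, by at most $c\ell$ positions, to a port outside it. A port outside the pockets lies in $\mathcal Y$ exactly when it lies in $C$. After $O(\Lambda)$ probes we have a port in $\mathcal Y$ and a port in $\mathcal Y'$ with only pocket ports between them. The last edge between them is crossing, and we delete it.

When $C$ is the only big component in its piece, no crossing edge remains. We then restore the deleted edges and list the links. The result depends only on $A$ and the two families.

*Sizes of the families.* For each separation let $r=\min\{|\mathcal Y|,|\mathcal Y'|\}\ge1$. The separation divides a piece into two parts, each of weight at least $rQ/\Delta$. Consider the sum of $w\log w$ over the weights $w$ of the clusters of this type. It drops by at least $rQ/\Delta$ in the separation, and it grows by $O(\Lambda)$ per unit of added weight. Hence
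$$\sum r=O(\Lambda\omega/Q).\tag{1}$$

*Counting the links.* Fix all random bits in the whole data structure, and those of the user, except the labels drawn for this type in this reducer or filter. Each time the loop tests (C2) for a piece of this type, record either "pass" or the triple $(A,j,\{\mathcal Y,\mathcal Y'\})$. Call the resulting sequence the *transcript*.

The spanning forests of $\Gamma$, $\Gamma_A$ and $\Gamma_{A,j}$ influence only the running time. The free labels influence everything else only through the recorded outcomes. Thus a transcript determines the execution, including all later operations and all links.

Each drawn label occurs in at most one link, because the edges of a link are cut. A link with all its edges labeled $j$ is impossible. So a fixed finite transcript with $b$ links is a prefix of the actual one with probability at most $e^{-\gamma b}$, where $\gamma=c^{-c}$.

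Let $v=\Delta2^\Lambda$, which bounds the number of large blocks in a piece, and let $J$ be the number of pairs $(A,j)$. Give "pass" the value $1-1/Q$, and give a triple the value $(QJ)^{-1}(2v)^{-r}$. The values of the possible outcomes of one test sum to at most $1$, since $(1+\frac1{2v})^v-1<1$. Let the value $\pi$ of a transcript be the product of the values of its outcomes. Then the values of any prefix-free set of transcripts sum to at most $1$.

Let $z$ be the supremum of $\gamma b-\ln(1/\pi)$ over all prefixes of the actual transcript. The minimal transcripts for which this quantity exceeds $y$ form a prefix-free set, and each occurs with probability at most $e^{-y}\pi$. Thus $\Pr[z>y]\le e^{-y}$.

Finally, by Lemma 8 and (1),
$$\ln(1/\pi)=O\Big(M/Q+\Lambda\sum r\Big)=O(M/Q+\Lambda^2\omega/Q).$$
As each link has fewer than $c$ edges, the bound follows. ∎

We define $\zeta$ as $\log^2n$ times the largest $z$ over all active types of all reducers and filters. The structure of Theorem 1 contains $\log^{O(1)}n$ of these, so $\mathbb E\,\zeta=O(\log^2n\log\log n)$. Note that $a^2z=O(\zeta)$.

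## 4 The Reducer

The reducer uses a large threshold $Q$, so that links are rare. It therefore cannot afford to cut out every medium block. Instead it asks the smaller contractor to replace such a block by an equivalent of lower volume.

Call the given $a'$-contractor *inner*, and let $\kappa\ge1$ be a constant such that its exposures are at most $\kappa$ times its load. Set
$$Q=\beta a^4,\qquad \kappa_1=16\kappa,\qquad \ell=\lceil2c\kappa_1(1+2c\sigma)\rceil,\qquad q=c^2\ell .$$

We keep a set of *outer* edges that contains $B$. The inner contractor stores $G$ with every outer edge opened. The set $K$ consists of the outer edges and the inner contractor's output, so $K$ is linked in $G$. When we cut an edge that is not yet outer, we open it in the inner contractor. The output of the reducer is $B$, which is linked in $G$ by Lemmas 1(a), 7 and 8.

There are two types. *Working* nodes are active, with threshold $Q$, and new vertices are working. *Closed* nodes are inactive. Any edge that enters $K$ inside a closed node is cut at once, so a closed piece has no live edge.

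The operations are handled as follows.

- Add and Remove are passed to the inner contractor.
- Expose$(e)$ is passed to it if $e\notin K$. Then $e$ is cut, if it is live.
- Open and Join concern only edges of $B$. These are outer, so the inner contractor is not involved.
- Shrink$(Z)$ makes every node of $Z$ working and every edge of $B$ in $Z$ live. These edges remain outer. We find them, and the closed nodes, by listing the dead ports on a spanning forest of $G$.

The handler receives a medium block $Y$ of volume $x$ whose nodes contain $g$ vertices of $G$. It does one of two things.

**Compress**, if $g\le\beta Q$ and $d(Y)\le x/\kappa_1$. In the inner contractor, open the live edges leaving $Y$ that are not yet outer, and join the live outer edges with both ends in $Y$. The vertices of $Y$ now form one inner component. Shrink it, and update $K$ accordingly.

**Close**, otherwise. Cut every live edge incident to $Y$, and make its nodes closed.

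Inner components merge only in a compression, so they have at most $\beta Q\le2^{a'}$ vertices, as required.

*Proof of Lemma 3. Compressions.* Let $x_{\mathrm{tot}}$ be the total volume of the compressed blocks, and $\rho$ the number of inner exposures. By Lemma 6(a), at most $cx/\ell\le x/\kappa_1$ live edges leave a compressed block. So the shrunk inner component has at most $2x/\kappa_1$ terminals. The block's other ports, at least $x/2$ of them, are destroyed by the inner Shrink. Ports of $K$ are created only by Add and by inner exposures. Hence
$$\rho\le\kappa\,(P+2x_{\mathrm{tot}}/\kappa_1+\zeta),\qquad x_{\mathrm{tot}}/2\le P+2\rho .$$
Since $\kappa_1=16\kappa$, these give $x_{\mathrm{tot}}=O(L)$ and $\rho=O(L)$.

*Closings.* Let $y$ be the total volume of the blocks that were closed, and $b$ the number of edges cut by separations. Apply Lemma 9 to the working pieces. Closing a block of volume $x$ adds at most $cx/\ell$ dead ports to the working pieces, so
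$$\mu\le2L+2b+cy/\ell .$$
Including those made by violators, at most $(1+2c\sigma)\mu$ dead ports appear in working pieces.

A block closed because $d(Y)>x/\kappa_1$ charges its volume to its dead ports, at rate $\kappa_1$. Each appearance of a port is charged once. A block closed because $g>\beta Q$ has $x<Q<g/\beta$, and charges $1/\beta$ to each of its vertices. A vertex is closed at most once after its creation and after each Shrink of its component. Therefore
$$y\le\kappa_1(1+2c\sigma)\mu+(P+V)/\beta .$$
By the choice of $\ell$, the term $cy/\ell$ in $\mu$ contributes at most $y/2$ to the right side. Writing $D=L+V/\beta$, we get that $y$ and $\mu$ are $O(D+b)$.

*Exposures and steps.* Every cut edge is due to an Expose, an inner exposure in a closed node, a closing, a violator or a separation. So there are $O(D+b)$ exposures. The steps of a Shrink are proportional to its terminals and to the dead ports that it destroys, and each of the latter was created by an Add or an exposure. All other steps are counted by $P$, $\rho$, $x_{\mathrm{tot}}$, $y$ and the exposures. Thus $M=O(D+b)$.

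*Separations.* Apply Lemma 10 with $\Lambda=2a$, weighing each node by its number of vertices. Compressions and inner exposures do not change the clusters of $B$. So $\omega\le P+V$, and
$$b=O\big(a^2(P+V)/Q+(D+b)/Q+z\big).$$
As $Q=\beta a^4$ is large and $a^2z=O(\zeta)$, this gives $b=O(D/a^2)$.

Hence there are $O(D)$ exposures and $O(D)$ steps, and the search for links takes $O(\tau(a)D)$ time. The handler inspects a block of volume $x$ in $O(ax)$ time. The inner contractor has load $O(D)$ and receives $O(D)$ operations. Each operation of the reducer needs $O(\tau(a))$ further time for the spanning forest of $G$. The total is $O((\tau(a)+T')(D+N))$. ∎

## 5 The Filter

The filter must shrink its input only by a constant factor, so it can cut out medium blocks. The blocks that it cuts out are small, and we treat them in the same way with a lower threshold. After two rounds they are small enough for the local search of Lemma 8.

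There are three types. Types $1$ and $2$ are active, with thresholds $Q_1=\Lambda_1^4$ and $Q_2=\Lambda_2^4$, where
$$\Lambda_1=a+\lceil\log\Delta\rceil,\qquad \Lambda_2=\lceil\log(2Q_1+2)\rceil .$$
Type $3$ is inactive, and $q=2Q_2$. New vertices have type $1$.

The handler *carves* a medium block: it cuts the live edges leaving the block and raises the block's type by one. Whenever new ports bring a piece of type $k\ge2$ to volume at least $2Q_{k-1}$, we immediately *reset* that piece to type $1$. In particular, inactive pieces have volume at most $q$.

An edge added to $K$ becomes live, and Expose cuts it. Shrink$(Z)$ makes the edges of $B$ in $Z$ live, replaces $K$ inside $Z$, and gives all nodes of $Z$ type $1$. Every operation ends with the repair loop, so $B$ is linked in $G/K$ by Lemmas 7 and 8.

*Proof of Lemma 4.* Call a port *fresh* from the moment it is counted in $W$ until its type next changes. Pieces merge only in a Shrink, so a piece of type $k\ge2$ descends from a single carved block. That block had volume less than $Q_{k-1}$. At a reset, more than half of the piece's ports are therefore fresh, and all of them stop being fresh. So resets have total volume at most $2W$.

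After being counted in $W$, or reset, a port is carved at most twice before its next reset. The carved blocks thus have total volume at most $6W$. By Lemma 6(a), carving cuts at most $6cW/\ell$ edges.

Between being counted in $W$ and being destroyed or counted again, a port takes part in $O(1)$ steps other than changes of type. Hence $M=O(W)$.

Apply Lemma 10 to each type $k\in\{1,2\}$, with volumes as weights and $\Lambda=\Lambda_k$. In both cases $\omega=O(W)$. So separations of type $k$ cut
$$b_k=O(W/\Lambda_k^2+z)$$
edges. Finding them takes $O((\tau(a)+a\Lambda_k)\,b_k)=O(\tau(a)(W+\zeta))$ time. Together with Lemma 8, this proves the time bound.

For the exposures, Lemma 9 applies with
$$\mu\le2L+2(b_1+b_2)+12cW/\ell ,$$
and the total number of exposures is at most $(1+c\sigma)\mu$. Choose the constant $\ell$ so that $12c(1+c\sigma)/\ell\le\varphi/2$. Since $a\ge\log^{\varepsilon/3}n$, both $\Lambda_1$ and $\Lambda_2$ grow with $n$. For large $n$, the terms $b_1$ and $b_2$ therefore contribute at most $\varphi W/2+O(\zeta)$. The total is at most $O(L)+\varphi W$. ∎

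This completes the proof of Theorem 1.
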